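\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\tHam}{\widetilde{\mathit{Ham}}}

\begin{document}

\title{$C^0$-rigidity of iterated Poisson brackets:\\ a dichotomy in every order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Entov and Polterovich found that a functional built from the
extrema of the two double Poisson brackets of $F$ and $G$ is lower
semicontinuous in the uniform norm precisely when both brackets enter
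it. We prove this dichotomy for the brackets $\ad_F^NG$ and $\ad_G^NF$
of every order, on every symplectic manifold. The rigid half needs no
control of mixed brackets and comes with a power-law rate. The flexible
half solves a problem of Entov and Polterovich. The main tool is a
product formula, in Hofer's metric, for the flows of iterated brackets.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The Poisson bracket is a differential expression, yet it resists
perturbations that are small only in the uniform norm. This was
discovered by Cardin and Viterbo \cite{CV} and developed in
\cite{Z,Hum,EP1,Buh}. For the double bracket, Entov and Polterovich
\cite{EP2} showed that the strength of the resistance depends on which
brackets are measured. Here we extend their theorem to brackets of
arbitrary order.

\subsection{A dichotomy}

Throughout, $(M,\omega)$ is a connected symplectic manifold, open or
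closed, functions on $M$ are smooth and compactly supported, and
$\|\cdot\|$ is the uniform norm. We write $\ad_FG=\{G,F\}$. For
$N\geq2$ and a non-zero vector $v\in[0,\infty)^4$ put
\begin{align*}
\Phi^v_N(F,G)={}&v_1\max\ad_F^NG-v_2\min\ad_F^NG\\
&+v_3\max\ad_G^NF-v_4\min\ad_G^NF .
\end{align*}
A bracket has zero integral, so each of the four summands is
non-negative. For a non-negative functional $\Phi$ let
$\overline\Phi(F,G)$ be the lower limit of $\Phi(F',G')$ as
$(F',G')\to(F,G)$ uniformly. Lower semicontinuity means
$\overline\Phi=\Phi$. As in \cite{EP2}, $\Phi$ is \emph{weakly robust}
if $\overline\Phi$ is positive wherever $\Phi$ is.

\begin{thm}[Dichotomy]\label{thm-main}
Let $N\geq2$.
\begin{itemize}
\item[(i)] If $v_1+v_2=0$ or $v_3+v_4=0$, then $\Phi^v_N$ is weakly
robust and is not lower semicontinuous. The ratio
$\overline{\Phi^v_N}/\Phi^v_N$ takes arbitrarily small values.
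\item[(ii)] If $v_1+v_2>0$ and $v_3+v_4>0$, then $\Phi^v_N$ is lower
semicontinuous.
\end{itemize}
\end{thm}

For $N=2$ this is \cite[Theorem 1.1]{EP2}, with $v_1$ and $v_2$
interchanged, except for the statement about the ratio, which answers
the question raised in \cite[Remark 4.3]{EP2}. For $N\geq3$, weak
robustness of $\osc\ad_F^NG$, where $\osc=\max-\min$, was proved in
\cite[Proposition 6.2]{EP2}. The failure of its semicontinuity was posed
there as Problem 6.4, and the rigid case was left open.

\subsection{The convergence rate}

Part (ii) rests on a stronger fact: a bound on a single double bracket
makes the maxima of all the brackets $\ad_F^NG$ semicontinuous.

\begin{thm}[Convergence rate]\label{thm-rate}
For each $N\geq3$ there is $\kappa=\kappa(N)>0$ with the following
property. Given $F,G$ and $K>0$, there is a constant $C$ such that
$$\max\ad_{F'}^NG'\;\geq\;\max\ad_F^NG-C\epsilon^\kappa$$
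whenever $\|F'-F\|\leq\epsilon$, $\|G'-G\|\leq\epsilon$ and
$\|\{\{F',G'\},G'\}\|\leq K$.
\end{thm}

It follows that in case (ii) of Theorem~\ref{thm-main}, with $N\geq 3$,
a perturbation of size $\epsilon$ lowers $\Phi^v_N(F,G)$ by at most
$O(\epsilon^\kappa)$. For the ordinary and the double bracket, power
laws of this kind are due to Buhovsky \cite{Buh} and to Entov and
Polterovich \cite[Theorem 1.3]{EP2}.

As in \cite{EP1,EP2}, we compare Hofer lengths of products of the flows
of $F$ and $G$, and the only input from hard symplectic topology is
McDuff's theorem on short geodesics. The difficulty is that the Taylor
expansion of such a product involves all Lie monomials of a given order,
as in the work of Entov, Polterovich and Rosen \cite{EPR}, whereas
$\Phi^v_N$ contains only two of them.

We proceed instead by induction on $n$, showing that the flows of
$G,\ad_FG,\dots,\ad_F^nG$ almost commute in Hofer's metric. In the span
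of these functions the inductive hypothesis applies to one hyperplane.
Conjugation by the flow of $F$ moves this hyperplane, and suitable
positions of it yield a basis in which every two vectors lie in a common
good hyperplane. The resulting estimates are then summed over all time
scales. Conjugation was used to produce the series
$\sum s^k\ad_F^kG/k!$ by Humili\`ere \cite{Hum}. The summation is a
variant of the sewing argument of rough path theory, see \cite{FPM}.

\subsection{Failure of semicontinuity}

Entov and Polterovich also asked about the semicontinuity of
$\osc p_{k,m}$, where
$$p_{k,m}(F,G)=\ad_H^mG,\qquad H=\ad_G^kF,\qquad k\geq0,\ m\geq1 .$$
Note that $p_{0,N}=\ad_F^NG$ and $p_{k,1}=-\ad_G^{k+1}F$.

\begin{thm}\label{thm-flex}
For every $k\geq0$ there are functions $G$ and $F_1,F_2,\dots$ on $M$
such that for each $m\geq2$
$$\max p_{k,m}(F_\nu,G)\to+\infty,\qquad
\min p_{k,m}(F_\nu,G)\to-\infty\qquad(\nu\to\infty),$$
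while $\liminf_{F'\to F_\nu}\|p_{k,m}(F',G)\|$ is bounded independently
of $\nu$.
\end{thm}

Hence $\osc p_{k,m}$ is lower semicontinuous only for $(k,m)=(0,1)$.
(For $m=1$, $k\geq 1$, apply the theorem to $p_{0,k+1}$ with $F$ and $G$
interchanged.)

\subsection{Mixed brackets}

Let $\cP_N$ be the set of Lie monomials in $F,G$ with $N$ brackets. The
general functional proposed in \cite[Section 6]{EP2} is
\begin{equation}\label{eq-general}
\Phi(F,G)=\sum_{p\in\cP_N}\big(\alpha_p\max p(F,G)-\beta_p\min p(F,G)\big),
\qquad\alpha_p,\beta_p\geq0 .
\end{equation}
We say that $p$ \emph{occurs} in $\Phi$ if $\alpha_p+\beta_p>0$.

\begin{thm}\label{thm-surface}
Let $\dim M=2$ and $N\geq3$. Every functional \eqref{eq-general} in
which both $\ad_F^NG$ and $\ad_G^NF$ occur is lower semicontinuous.
\end{thm}

In higher dimensions we obtain only a partial analogue
(Corollary~\ref{cor-mixed}).

\medskip
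\noindent{\sc Organization of the paper.} Section~\ref{sec-LK} contains
the interpolation inequality behind weak robustness.
Theorem~\ref{thm-rate} is proved in Section~\ref{sec-Hofer} and
Theorem~\ref{thm-flex} in Section~\ref{sec-example}. They are combined
in Section~\ref{sec-end} to give Theorem~\ref{thm-main}. Mixed brackets
and open questions are the subject of Section~\ref{sec-disc}.

\medskip
\noindent{\bf Convention on the Poisson bracket.} Our signs are those of
\cite{EP2}. If $f_s$ is the Hamiltonian flow of $F$, then
$\frac{d}{ds}P\circ f_s=\{P,F\}\circ f_s$. In Darboux coordinates
$\{q,p\}=1$.

\section{The Landau--Kolmogorov inequality}\label{sec-LK}

We need Kolmogorov's inequality with a one-sided bound on the top
derivative. For functions of one variable this goes back to H\"ormander
\cite{Hor}. Sharp constants are irrelevant here, so a short proof
suffices.

\begin{prop}\label{prop-LK}
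For $1\leq k<N$ and either choice of sign,
$$\|\ad_F^kG\|\leq C_N\,\|G\|^{1-k/N}\big(\max(\pm\ad_F^NG)\big)^{k/N}.$$
\end{prop}

\begin{proof}
Replacing $G$ by $-G$ if necessary, take the plus sign. Fix $x\in M$ and
put $u(s)=G(f_sx)$. Then $|u|\leq a:=\|G\|$ and
$u^{(N)}\leq b:=\max\ad_F^NG$. Let $r>0$. By the mean value theorem for
finite differences, every interval of length $kr$ contains a point where
$|u^{(k)}|\leq2^kar^{-k}$. Take $k=N-1$ and use one such interval on each
side of a given point. Since $u^{(N-1)}(s)-bs$ is non-increasing,
$$\sup|u^{(N-1)}|\leq2^{N-1}ar^{1-N}+(N-1)br .$$
For smaller $k$ we have
$\sup|u^{(k)}|\leq2^kar^{-k}+kr\sup|u^{(k+1)}|$. Downward induction
gives $\sup|u^{(k)}|\leq C_N(ar^{-k}+br^{N-k})$, and it remains to
optimize in $r$.
\end{proof}

\section{Iterated brackets via Hofer's geometry}\label{sec-Hofer}

\subsection{Preliminaries}

If $M$ is closed, all Hamiltonians in this section are normalized to have
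zero mean. Normalization changes no bracket and at most doubles uniform
distances. Let $\tHam(M)$ be the universal cover of the group of
compactly supported Hamiltonian diffeomorphisms, and let
$\phi_P\in\tHam(M)$ be the element generated by $P$ in time one. Thus
$f_s=\phi_{sF}$. Set
$$\rho(x)=\inf\int_0^1\max_MP_t\,dt,\qquad
d(x,y)=\max\big(\rho(x^{-1}y),\rho(y^{-1}x)\big),$$
where the infimum is over time-dependent Hamiltonians generating $x$. The
functional $\rho$ is non-negative, subadditive and conjugation invariant.
Hence $d$ is a bi-invariant pseudo-metric, and
$$|\rho(x)-\rho(y)|\leq d(x,y),\qquad d(xy,x'y')\leq d(x,x')+d(y,y').$$
For autonomous $P,Q$ we have
\begin{gather}
\rho(\phi_Q^{-1}\phi_P)\leq\max(P-Q),\qquad
d(\phi_P,\phi_Q)\leq\|P-Q\|,\label{eq-lip}\\
f_{-s}\,\phi_P\,f_s=\phi_{P\circ f_s},\label{eq-conj}\\
d(\phi_P\phi_Q,\phi_{P+Q})\leq\|\{P,Q\}\|.\label{eq-sum}
\end{gather}
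The first two lines are standard, and \eqref{eq-lip} also holds for
time-dependent Hamiltonians after integration in time
\cite[Proposition 3.1]{EP2}. This gives \eqref{eq-sum}, because the path
$\phi_{tP}\phi_{tQ}$ is generated by $P+Q\circ\phi_{-tP}$, which is
within $t\|\{P,Q\}\|$ of $P+Q$.

We use McDuff's theorem (\cite[Proposition 1.5]{McD1} for closed $M$,
\cite[Proposition 1.7]{McD2} for open $M$) in the form quoted in
\cite{EP1,EP2}: for every autonomous normalized $P$,
\begin{equation}\label{eq-McD}
\rho(\phi_{tP})=t\max P\quad\text{for all sufficiently small }t>0 .
\end{equation}

\subsection{The flows of the brackets $\ad_F^kG$}

Write $G_k=\ad_F^kG$. For $a=(a_0,\dots,a_n)\in\R^{n+1}$ put
$$|a|=\max_k|a_k|,\qquad G(a)=\sum_{k=0}^na_kG_k,\qquad
\phi(a)=\phi_{G(a)} .$$
Objects built from a second pair $(F',G')$ are marked by primes. Call the
pair $(F,G)$ \emph{$(n,K)$-tame} if
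$$\|\{G_0,G_1\}\|\leq K\qquad\text{and}\qquad
\|G_k\|\leq K\quad(0\leq k\leq n+1).$$
Observe that $\{G_0,G_1\}=\{\{F,G\},G\}$.

\begin{prop}\label{prop-key}
For each $n\geq0$ there are $\gamma_n,\kappa_n\in(0,1]$ such that the
following holds for all $(n,K)$-tame pairs, with $C=C(n,K)$.
\begin{itemize}
\item[$(A_n)$] If $t>0$ and $a,b\in\R^{n+1}$ satisfy $|a|,|b|\leq t$, then
$$d\big(\phi(a+b),\phi(a)\phi(b)\big)\leq Ct^{1+\gamma_n}.$$
\item[$(B_n)$] If $\|F'-F\|,\|G'-G\|\leq\epsilon\leq1$ and $|a|\leq1$, then
$$d\big(\phi(a),\phi'(a)\big)\leq C\epsilon^{\kappa_n}.$$
\end{itemize}
\end{prop}

The proof is by induction and occupies the rest of this subsection. For
$n=0$ take $\gamma_0=\kappa_0=1$. Let $n\geq1$, assume $(A_{n-1})$ and
$(B_{n-1})$, and write $\gamma=\gamma_{n-1}$. The letter $C$ stands for
constants that depend only on $n$ and $K$.

For $0<h\leq1$ we replace $G_n$ by the difference quotient
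$(G_{n-1}\circ f_h-G_{n-1})/h$ and define
$$\Psi_h(a)=\phi(a_0,\dots,a_{n-1},0)\cdot
f_{-h}\,\phi_{cG_{n-1}}\,f_h\cdot\phi_{-cG_{n-1}},\qquad c=a_n/h .$$
Errors will be measured by
$$\delta(t,h)=th+(t/h^n)^{1+\gamma}.$$

\begin{lemma}\label{lem-planes}
Let $n\geq2$, $|a|,|b|\leq t$ and $0<h\leq1$. Then
\begin{align}
d\big(\Psi_h(a+b),\Psi_h(a)\Psi_h(b)\big)&\leq C\delta(t,h),\label{eq-add}\\
d\big(\Psi_h(a),\Psi_{h/2}(a)\big)&\leq C\delta(t,h).\label{eq-half}
\end{align}
\end{lemma}

\begin{proof}
Write $x\approx y$ if $d(x,y)\leq C\delta(t,h)$. Let $e_0,\dots,e_n$ be
the standard basis of $W=\R^{n+1}$. All vectors of $W$ used below have
norm bounded in terms of $n$, and so is the number of approximations
made. Put $\tau=t/h^n$ and
$$E(w)=\tau\sum_{k=0}^nw_kh^kG_k,\qquad\theta(w)=\phi_{E(w)},\qquad
T_se_k=\sum_{j=0}^{n-k}\frac{s^j}{j!}\,e_{k+j}.$$
The $T_s$ form a one-parameter group of linear maps of $W$. Since
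$\|G_{n+1}\|\leq K$, Taylor's formula along the flow of $F$ gives
$$\|E(w)\circ f_{sh}-E(T_sw)\|\leq C\tau h^{n+1}=Cth\qquad(0\leq s\leq1).$$
By \eqref{eq-lip} and \eqref{eq-conj},
\begin{equation}\label{eq-shift}
f_{-sh}\,\theta(w)\,f_{sh}\approx\theta(T_sw).
\end{equation}
Let $W_0=\{w_n=0\}$ and $W_s=T_sW_0$. We claim that for $s\in[0,1]$
\begin{equation}\label{eq-hyper}
\theta(w+w')\approx\theta(w)\theta(w')\quad\text{if }w,w'\in W_s .
\end{equation}
For $s=0$ this is $(A_{n-1})$, applied to coefficient vectors of norm at
most $C\tau$. The general case follows by conjugating with $f_{sh}$ and
using \eqref{eq-shift}.

The hyperplane $W_s$ is the kernel of the functional
$$\ell_s(w)=(T_{-s}w)_n=\sum_{k=0}^n\frac{(-s)^{n-k}}{(n-k)!}\,w_k .$$
As $n+1\geq3$, we can fix distinct numbers $s_0,\dots,s_n\in[0,1]$ that
include $0$, $\frac12$ and $1$. By Vandermonde's determinant the
$\ell_{s_j}$ form a basis of $W^*$. Let $u_0,\dots,u_n$ be the dual basis
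of $W$, and define
$$\Theta(w)=\theta\big(\ell_{s_0}(w)u_0\big)\cdots
\theta\big(\ell_{s_n}(w)u_n\big).$$
Any two vectors $u_i,u_j$ lie in a common hyperplane $W_{s_l}$: take any
$l\neq i,j$. By \eqref{eq-hyper} we may therefore interchange adjacent
factors of the form $\theta(\alpha u_i)$, $\theta(\beta u_j)$, and merge
them when $i=j$. Consequently
\begin{equation}\label{eq-Theta}
\Theta(w+w')\approx\Theta(w)\Theta(w')\quad\text{for }w,w'\in W .
\end{equation}
If $w\in W_{s_l}$, the $l$-th factor of $\Theta(w)$ is trivial and the
arguments of the others lie in $W_{s_l}$. So \eqref{eq-hyper} also gives
\begin{equation}\label{eq-agree}
\Theta(w)\approx\theta(w)\quad\text{for }w\in W_0\cup W_{1/2}\cup W_1 .
\end{equation}

Now associate to $a$ the vector $w$ with $w_k=a_kh^{n-k}/t$. It depends
linearly on $a$, and $|w|\leq|a|/t$, $E(w)=G(a)$. For
$s\in\{\frac12,1\}$ put $z=(w_n/s)e_{n-1}\in W_0$. Then
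$E(z)=\frac{a_n}{sh}G_{n-1}$ and $T_sz-z=w_ne_n$. Using
\eqref{eq-shift}, then \eqref{eq-agree} and \eqref{eq-Theta}, we obtain
\begin{align*}
\Psi_{sh}(a)&=\theta(w-w_ne_n)\cdot f_{-sh}\theta(z)f_{sh}\cdot\theta(-z)\\
&\approx\theta(w-w_ne_n)\,\theta(T_sz)\,\theta(-z)\approx\Theta(w).
\end{align*}
The right-hand side is the same for both values of $s$, which proves
\eqref{eq-half}. The same formula for $b$ and $a+b$, together with
\eqref{eq-Theta}, proves \eqref{eq-add}.
\end{proof}

We next compare $\Psi_h(a)$ with the true flow. Subdividing time with $h$
fixed would cost an error of order $th$ at every scale, and the sum would
diverge. We therefore shrink $h$ together with the time step.

\begin{lemma}\label{lem-sew}
If $n\geq1$, $|a|\leq t$ and $0<h\leq1$, then
$d(\Psi_h(a),\phi(a))\leq C\delta(t,h)$.
\end{lemma}

\begin{proof}
Suppose first that $n=1$, so $\gamma=1$. Here
$\{G(a),G(b)\}=(a_0b_1-a_1b_0)\{G_0,G_1\}$, and \eqref{eq-sum} gives
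\begin{equation}\label{eq-A1}
d\big(\phi(a+b),\phi(a)\phi(b)\big)\leq2K|a||b| .
\end{equation}
By Taylor's formula, $\Psi_h(a)$ is within $Kth$ of
$\phi(a_0,0)\phi(c,a_1)\phi(-c,0)$. By \eqref{eq-A1} this product is
within $C(t/h)^2$ of $\phi(a)$, as required.

Let $n\geq2$. Fix an integer $L$ with $L^\gamma\geq2^{n(1+\gamma)+1}$; in
particular $L\geq8$. Put
$$t_j=t/L^j,\qquad h_j=h/2^j,\qquad x_j=\Psi_{h_j}(a/L^j)^{L^j}.$$
Applying \eqref{eq-add} $L-1$ times and \eqref{eq-half} $L$ times, we get
$$d\big(\Psi_{h_j}(a/L^j),\Psi_{h_{j+1}}(a/L^{j+1})^L\big)
\leq C\delta(t_j,h_j).$$
Hence, by the choice of $L$,
\begin{align*}
d(x_j,x_{j+1})&\leq CL^j\delta(t_j,h_j)\\
&=C\Big(2^{-j}th+\big(2^{n(1+\gamma)}L^{-\gamma}\big)^j
(t/h^n)^{1+\gamma}\Big)\leq C2^{-j}\delta(t,h).
\end{align*}
Thus $d(\Psi_h(a),x_j)\leq C\delta(t,h)$ for all $j$.

It remains to check that $d(x_j,\phi(a))\to0$. For this we may use a
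constant $C'$ that depends on the smooth pair $(F,G)$ itself. By
\eqref{eq-conj}, $\Psi_h(a)$ is the product of three elements generated
by autonomous Hamiltonians whose $C^1$-norms are at most $C't/h$ and whose
sum is within $Kth$ of $G(a)$. By \eqref{eq-lip} and \eqref{eq-sum},
$$d(\Psi_h(a),\phi(a))\leq C'(th+t^2/h^2).$$
Apply this to $a/L^j$, $t_j$, $h_j$. Since $\phi(a)=\phi(a/L^j)^{L^j}$,
$$d(x_j,\phi(a))\leq C'\big(2^{-j}th+(4/L)^jt^2/h^2\big)\to0 .\qedhere$$
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop-key}]
Put $\gamma_n=\gamma/(1+n(1+\gamma))$. For $t\leq1$ and
$h=t^{\gamma_n}$ we have $\delta(t,h)=2t^{1+\gamma_n}$. So for $t\leq1$,
statement $(A_n)$ follows from \eqref{eq-A1} if $n=1$, and from
\eqref{eq-add} and Lemma~\ref{lem-sew} if $n\geq2$. For $t\geq1$ it holds
because all the elements involved are within $Ct$ of the identity.

To prove $(B_n)$, let $m$ be a positive integer, $t=1/m$ and
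$h=t^{\gamma_n}$. The element $\Psi_h(a/m)$ is a product of $f_h$,
$f_{-h}$ and three elements $\phi(b)$ with $b_n=0$ and
$|b|\leq t/h\leq1$. By $(B_{n-1})$ and \eqref{eq-lip} it lies within
$C\epsilon^{\kappa_{n-1}}$ of $\Psi'_h(a/m)$. Lemma~\ref{lem-sew},
applied to both pairs, now yields
$$d(\phi(a),\phi'(a))\leq m\,d\big(\phi(a/m),\phi'(a/m)\big)
\leq C\big(m^{-\gamma_n}+m\epsilon^{\kappa_{n-1}}\big).$$
Taking $m=\lceil\epsilon^{-\kappa_{n-1}/2}\rceil$ gives $(B_n)$ with
$\kappa_n=\gamma_n\kappa_{n-1}/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-rate}}

In this proof constants may depend on $F,G,K,N$. As $\max G'_N\geq0$, it
is enough to consider small $\epsilon$. We may also assume that
$\max G'_N\leq\max G_N$. By Proposition~\ref{prop-LK}, both pairs are
then $(n,K_1)$-tame, where $n=N-2\geq1$ and $K_1$ does not depend on
$(F',G')$.

For $0<h\leq\frac12$ consider the functions
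$$P=hG_n-2G_{n-1},\qquad Q=-hG_n-2G_{n-1}.$$
Integration by parts along the flow of $F$ gives the error formula of the
trapezoid rule:
\begin{equation}\label{eq-trap}
P\circ f_h-Q=\int_0^hs(h-s)\,G_N\circ f_s\,ds .
\end{equation}
The kernel is non-negative, with integral $h^3/6$. Put $t=h^4$ and
$$x=\phi_{tQ}^{-1}\,f_{-h}\,\phi_{tP}\,f_h=\phi_{tQ}^{-1}\phi_{tP\circ f_h},$$
and define $x'$ in the same way from $(F',G')$. By \eqref{eq-lip} and
\eqref{eq-trap},
$$\rho(x')\leq\tfrac16h^7\max G'_N .$$
For the fixed pair $(F,G)$, the right-hand side of \eqref{eq-trap} equals
$\frac16h^3G_N+O(h^4)$. Hence \eqref{eq-lip} and \eqref{eq-sum} give
$d(x,\phi_{h^7G_N/6})\leq C(t^2+th^4)=2Ch^8$. By \eqref{eq-McD}, for all
$h$ below a threshold depending only on $F,G,N$,
$$\rho(x)\geq\tfrac16h^7\max G_N-Ch^8 .$$
Finally, $d(x,x')\leq C\epsilon^{\kappa_n}$ by $(B_n)$. The three
estimates imply
$$\max G_N-\max G'_N\leq C\big(h+\epsilon^{\kappa_n}h^{-7}\big).$$
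The choice $h=\epsilon^{\kappa_n/8}$ proves the theorem with
$\kappa=\kappa_{N-2}/8$.\qed

\section{Decreasing the brackets $p_{k,m}$}\label{sec-example}

Here we prove Theorem~\ref{thm-flex}. As in \cite[Section 4]{EP2}, we add
to a Hamiltonian $H$ a rapidly oscillating function of $H$. We choose it
so that the motion is concentrated in thin layers, in which $G$ becomes
an affine function of time.

\medskip
\noindent{\sc The functions $G$ and $F_\nu$.} Let $U$ be a small
neighborhood of the origin in a Darboux chart, and let $(p,q)$ be one
pair of conjugate coordinates. Choose $G$ and $F_0$ on $M$ with
$$G=q,\qquad F_0=(-1)^kp^{k+1}/(k+1)!\qquad\text{on }U .$$
On $U$ we have $\ad_G=-\partial_p$, so $H_0:=\ad_G^kF_0$ equals $p$
there. Take $\beta\in C_c^\infty(U)$ equal to $cF_0$ near the origin,
with $c>0$. After multiplying $\beta$ by a small constant, the function
$b=\ad_G^k\beta$ satisfies $|\partial_pb|\leq\frac12$. Put
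$$F_\nu=F_0+\beta\sin\nu q,\qquad H=\ad_G^kF_\nu=H_0+b\sin\nu q .$$
Near the origin $H=p(1+c\sin\nu q)$, and hence
$$\ad_H^mG=\nu^{m-1}R_m(\nu q),\qquad R_1(y)=1+c\sin y,\quad
R_{m+1}=R_1R_m' .$$
By induction each $R_m$ is periodic and non-constant, and takes both
signs if $m\geq2$. This proves the first assertion of the theorem.

\medskip
\noindent{\sc The perturbation.} Fix $\nu$ and let $\lambda=\{G,H\}$. On
$U$ we have $\frac12\leq\lambda\leq\frac32$, and $\lambda=1$ on
$U\setminus\supp\beta$. Independently of $\nu$, choose
$\chi\in C_c^\infty(U)$ equal to $1$ on an open set
$U'\supset\supp\beta$, and a smooth odd function $\psi$ on $\R$ equal to
$\frac12$ on $[\frac14,\infty)$. Define
$$\xi(\sigma,x)=\chi(x)\big(\psi(\sigma/\lambda(x))-\sigma\big),
\qquad|\sigma|\leq\tfrac12 ,$$
with $\xi=0$ for $x\notin U$. Near $\sigma=\pm\frac12$ this equals
$\chi(x)(\pm\frac12-\sigma)$, so $\xi$ is a smooth function on
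$\R/\Z\times M$. It is odd in $\sigma$ and thus has zero mean in
$\sigma$. Integrating $k$ times, we find a smooth $\Xi$ on
$\R/\Z\times M$, supported over $\supp\chi$, with
$(-\lambda\partial_\sigma)^k\Xi=\xi$.

For a function $Z$ on $\R/\Z\times M$ and $\eta>0$ write
$\langle Z\rangle(x)=Z(H(x)/\eta,x)$. Brackets of such functions $Z$ are
taken in $x$ with $\sigma$ fixed. Set
$$F'=F_\nu+\eta^{k+1}\langle\Xi\rangle .$$
Then $F'\to F_\nu$ uniformly as $\eta\to0$. The chain rule gives
$\ad_G\langle Z\rangle=\eta^{-1}\langle-\lambda Z_\sigma+\eta\ad_GZ\rangle$.
Therefore
$$H':=\ad_G^kF'=H+\eta\langle\zeta\rangle,\qquad
\zeta=(-\lambda\partial_\sigma+\eta\ad_G)^k\,\Xi ,$$
and $\zeta\to\xi$ in $C^\infty$ as $\eta\to0$. By the chain rule again,
$$\ad_{H'}\langle Z\rangle=\big\langle(1+\zeta_\sigma)\{Z,H\}
-\{\zeta,H\}Z_\sigma+\eta\{Z,\zeta\}\big\rangle .$$
The operator inside the angle brackets is a vector field on
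$\R/\Z\times M$. As $\eta\to0$ it converges in $C^\infty$ to
$$Y=(1+\xi_\sigma)\ad_H-\{\xi,H\}\,\partial_\sigma .$$
It follows that
$\limsup_{\eta\to0}\|p_{k,m}(F',G)\|\leq\max|Y^mG|$.

\medskip
\noindent{\sc The bound on $Y^mG$.} For $x\in U'$ and
$|\sigma|<\frac12$ put $r=\sigma/\lambda$. There
$$Y=\psi'(r)\big(\lambda^{-1}\ad_H-\{r,H\}\,\partial_\sigma\big),$$
so $Yr=0$ and $YG=\psi'(r)$. Hence $Y^mG=0$ over $U'$ for all $m\geq2$.
Over $M\setminus\supp\beta$ neither $H$ nor $\xi$ depends on $\nu$, so
$Y^mG$ does not depend on $\nu$ there. Thus $\max|Y^mG|$ is independent
of $\nu$, and Theorem~\ref{thm-flex} is proved.\qed

\begin{rem}{\rm
For $k=0$ the bracket $\{F',G\}$ stays bounded as $\eta\to0$. So in
Theorem~\ref{thm-rate} the bound on the double bracket cannot be replaced
by a bound on $\{F',G'\}$.}
\end{rem}

\section{The proof of the Dichotomy Theorem: conclusion}\label{sec-end}

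\noindent{\bf Proof of Theorem~\ref{thm-main}(i).} By symmetry we may
assume that $v_3=v_4=0$. Proposition~\ref{prop-LK} with $k=1$ gives
$$\Phi^v_N(F,G)\geq C_N^{-N}(v_1+v_2)\,
\frac{\|\{F,G\}\|^N}{\|G\|^{N-1}}\qquad(G\not\equiv0).$$
If $\Phi^v_N(F,G)>0$, then $\{F,G\}\not\equiv0$. The functional
$\|\{F,G\}\|$ is lower semicontinuous \cite{EP1}, so $\Phi^v_N$ is weakly
robust. For the pairs given by Theorem~\ref{thm-flex} with $k=0$ and
$m=N$, the values $\Phi^v_N(F_\nu,G)$ tend to infinity while
$\overline{\Phi^v_N}(F_\nu,G)$ stays bounded.\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{thm-main}(ii).} The case $N=2$ is
\cite[Theorem 1.1(ii)]{EP2}. Let $N\geq3$, and let $(F',G')$ be within
$\epsilon\leq1$ of $(F,G)$, with $\Phi^v_N(F',G')\leq\Phi^v_N(F,G)$. Then
each of $\ad_{F'}^NG'$ and $\ad_{G'}^NF'$ is bounded on at least one
side. By Proposition~\ref{prop-LK}, both $\|\ad_{F'}^2G'\|$ and
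$\|\ad_{G'}^2F'\|$ are bounded by a constant depending only on
$F,G,v,N$. Theorem~\ref{thm-rate} now applies to each of the four pairs
$(F,\pm G)$, $(G,\pm F)$. Adding the resulting inequalities with weights
$v_j$, we get
$$\Phi^v_N(F',G')\geq\Phi^v_N(F,G)-C\epsilon^\kappa .\qed$$

\begin{rem}{\rm
The two orders need not agree. The same proof works for functionals built
from $\ad_F^kG$ and $\ad_G^lF$ with any $k,l\geq3$.}
\end{rem}

\section{Mixed brackets: results and discussion}\label{sec-disc}

Proposition~\ref{prop-key} controls some mixed brackets in every
dimension.

\begin{cor}\label{cor-mixed}
Let $N\geq2$ and let $(F_i,G_i)\to(F,G)$ uniformly, with
$\|\ad_{F_i}^NG_i\|+\|\ad_{G_i}^NF_i\|$ bounded. Let $P$ and $Q$ be any
two of the functions $\ad_F^jG$, $\ad_G^jF$, $0\leq j<N$, and let
$P_i,Q_i$ be the same expressions in $F_i,G_i$. Then
$\liminf\max\{P_i,Q_i\}\geq\max\{P,Q\}$.
\end{cor}

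\begin{proof}
Normalize the functions. By Proposition~\ref{prop-LK}, all the pairs
involved, taken in either order, are $(N-1,K)$-tame for some $K$. By
$(B_{N-1})$, $\phi_{tP_i}\to\phi_{tP}$ and $\phi_{tQ_i}\to\phi_{tQ}$ with
respect to $d$ for $0<t\leq1$. We conclude by the commutator argument of
\cite{EP1}. Let
$$x=\phi_{tP}^{-1}\phi_{tQ}^{-1}\phi_{tP}\phi_{tQ}
=\phi_{tP}^{-1}\phi_{tP\circ\phi_{tQ}},$$
and define $x_i$ likewise. By \eqref{eq-lip},
$\rho(x_i)\leq t^2\max\{P_i,Q_i\}$. By \eqref{eq-lip}, \eqref{eq-sum} and
\eqref{eq-McD}, $\rho(x)=t^2\max\{P,Q\}+O(t^3)$. Let $i\to\infty$ and
then $t\to0$.
\end{proof}

On surfaces we can use $F$ and $G$ as coordinates and compare areas, an
idea that goes back to Zapolsky \cite{Z}.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm-surface}.} Let
$(F_i,G_i)\to(F,G)$ uniformly with $\Phi(F_i,G_i)$ bounded. By
Proposition~\ref{prop-LK}, the functions $\ad_{F_i}^jG_i$ and
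$\ad_{G_i}^jF_i$ are uniformly bounded for $j<N$. For $j=N$ they are
uniformly bounded on one side. It suffices to prove the following: if
$\pm p\in\cP_N$ and $p(F_i,G_i)\leq c$ for all $i$, then $p(F,G)\leq c$.

Put $H=\{F,G\}$ and $H_i=\{F_i,G_i\}$. Necessarily $c\geq0$, and $p(F,G)$
vanishes in the interior of $\{H=0\}$. By continuity it is enough to work
near a point $z$ with $H(z)\neq0$. Changing the signs of $G$ and $G_i$ if
necessary, assume that $H(z)>0$. Use $\Pi=(F,G)$ as a chart near $z$, and
let $\Pi_i=(F_i,G_i)$.

\medskip
\noindent{\sc Step 1: local inverses.} In this chart $\Pi_i$ converges
uniformly to the identity. So for a small disc centered at $z$ and large
$i$, the map $\Pi_i$ on this disc has degree one over the concentric disc
of half the radius. By the area formula, $\det d\Pi_i\geq\frac14$
somewhere in the disc. As $H_i=H\det d\Pi_i$, there are $c_0>0$ and
points $z_i\to z$ with $H_i(z_i)\geq2c_0$ for large $i$.

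Wherever $H_i\neq0$, the map $\Pi_i$ provides local coordinates $(x,y)$
in which
\begin{equation}\label{eq-coord}
\ad_{F_i}=-H_i\partial_y,\qquad\ad_{G_i}=H_i\partial_x .
\end{equation}
The double brackets are bounded, so the gradient of $H_i^2$ in these
coordinates is uniformly bounded. Hence there is $r>0$ such that
$H_i\geq c_0$ along every $\Pi_i$-lift, starting at $z_i$, of a segment
of length at most $2r$. The set $\{H_i\geq c_0\}$ is compact and $\Pi_i$
is a local diffeomorphism near it, so these lifts exist. For large $i$
they define a smooth right inverse $\iota_i$ of $\Pi_i$ on the disc $D$
of radius $r$ centered at $\Pi(z)$. We have
$\Pi\circ\iota_i\to\mathrm{id}$ uniformly. If $r$ is small, connectedness
keeps $\iota_i(D)$ inside the chart, and so the embeddings $\iota_i$
converge uniformly to $\Pi^{-1}$.

Put $h_i=H_i\circ\iota_i$ and $h=H\circ\Pi^{-1}$. The functions
$h_i\geq c_0$ are uniformly bounded and uniformly Lipschitz. For any disc
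$D'\subset D$, the integral $\int_{D'}h_i^{-1}dx\,dy$ is the area of
$\iota_i(D')$, and therefore converges to $\int_{D'}h^{-1}dx\,dy$. By the
Arzel\`a--Ascoli theorem, $h_i\to h$ uniformly on $D$.

\medskip
\noindent{\sc Step 2: convergence of derivatives.} By \eqref{eq-coord}
and induction on $j$, the derivatives $\partial_y^jh_i$ are uniformly
bounded for $j\leq N-2$, and $\partial_y^{N-1}h_i$ is uniformly bounded
on one side. Integrating in $y$, we see that $\partial_y^{N-1}h_i$ is
bounded in $L^1(D)$. Let $w_i=\chi\cdot(h_i-h)$, where $\chi$ is a
cut-off function supported inside $D$. By interpolation
$\partial_y^{N-3}w_i\to0$ uniformly, and so
$$\int(\partial_y^{N-2}w_i)^2
=-\int\partial_y^{N-3}w_i\cdot\partial_y^{N-1}w_i\to0 .$$
The same holds with $x$ in place of $y$. By Plancherel's theorem, all
derivatives of $h_i$ of order $N-2$ converge to those of $h$ in
$L^2_{loc}$. By the Sobolev embedding, derivatives of lower order
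converge in $L^s_{loc}$ for every $s<\infty$.

\medskip
\noindent{\sc Step 3: passing to the limit.} By the Jacobi identity,
$p(F,G)$ is a linear combination of expressions
$\ad_{Z_1}\cdots\ad_{Z_{N-1}}H$ with $Z_j\in\{F,G\}$. In view of
\eqref{eq-coord}, the inequality $p(F_i,G_i)\leq c$ reads
$$\partial_xq_1[h_i]+\partial_yq_2[h_i]\leq c/h_i .$$
Here $q_1,q_2$ are fixed polynomials in a function and its derivatives,
with $N-2$ differentiations in total in each monomial. A monomial thus
has at most one factor of order $N-2$, and Step 2 shows that
$q_j[h_i]\to q_j[h]$ in $L^1_{loc}$. The inequality passes to the limit
in the sense of distributions, giving $p(F,G)\leq c$ near $z$.\qed

\medskip

We were unable to remove the restriction on the dimension in this
theorem.

\begin{question}
Does Theorem~\ref{thm-surface} hold when $\dim M\geq4$?
\end{question}

Suppose that both $\ad_F^NG$ and $\ad_G^NF$ enter $\Phi$ through their
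maximum and their minimum. Then Corollary~\ref{cor-mixed} gives a
positive answer, provided that all monomials of $\Phi$ have the form
$\{P,Q\}$ described there. For $N=3$ every monomial has this form. The
first one not covered is $\ad_F^2\ad_G^2F$, of order four.

Finally, the exponent $\kappa(N)$ produced by our induction decreases
very quickly with $N$, and we do not claim that it is sharp.

\begin{question}
What is the best exponent in Theorem~\ref{thm-rate}?
\end{question}

\end{document}
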